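\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{\textbf{Theorem}}[section]
\newtheorem{defn}[thm]{\textbf{Definition}}
\newtheorem{prop}[thm]{\textbf{Proposition}}
\newtheorem{lem}[thm]{\textbf{Lemma}}
\newtheorem{cor}[thm]{\textbf{Corollary}}
\newtheorem{rem}[thm]{\textbf{Remark}}
\newtheorem*{thmn}{\textbf{Theorem}}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\til{\widetilde}
\def\Qbar{\overline{\mathbb{Q}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\la}{\mathrm{la}}
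\newcommand{\ad}{\mathrm{ad}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}

\title[$p$-adic automorphic forms and Arthur packets]{On \MakeLowercase{\textit{p}}-adic automorphic forms and Arthur packets for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} We prove that the prime-to-$p$ part of every member of a cohomological global $A$-packet of a definite unitary group, automorphic or not, comes from a $p$-adic automorphic eigenform. For $L$-packets the whole representation occurs. We assume that the totally real base field is not $\Q$ and that one of its places above $p$ is split, but make no assumption on slopes, ramification or residual representations.
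\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a CM field with maximal totally real subfield $F^+$, let $V$ be a totally positive definite hermitian space of dimension $n\geq 2$ over $F$, and put $G=\Res_{F^+/\Q}\mathrm{U}(V)$. Fix a prime $p$, an isomorphism $\Qbar_p\cong\C$ and a sufficiently large finite extension $E/\Q_p$. The $p$-adic automorphic forms of tame level $K^p$ make up the Banach space $\til H^0(K^p)$ of continuous functions $G(\Q)\backslash G(\A_f)/K^p\to E$. It carries commuting actions of $G(\Q_p)$ and of the tame Hecke algebra $\cH$. The classical forms are its locally algebraic vectors, and over $\Qbar_p$ they decompose as
\begin{equation}\label{classical}
\bigoplus_\pi m(\pi)\ \pi_\infty\otimes\pi_p\otimes(\pi_f^p)^{K^p}.
\end{equation}
Here $m(\pi)$ is the automorphic multiplicity and $\pi_\infty$ is viewed as an algebraic representation of $G(\Q_p)$.

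Let $\psi$ be a cohomological discrete Arthur parameter with global packet $\Pi_\psi$, and let $\til H^0(K^p)[\psi]$ be the corresponding eigenspace of the unramified Hecke operators. A member of $\Pi_\psi$ appears in (\ref{classical}) only if it satisfies the sign condition in Arthur's multiplicity formula. We show that this condition disappears when one looks at the whole eigenspace. Throughout the paper we assume

\medskip
\noindent\textit{Hypothesis $(\star)$: $F^+\neq\Q$, and at least one place of $F^+$ above $p$ splits in $F$.}

\begin{thmn}[Theorem \ref{mainthm}] Let $\pi\in\Pi_\psi$ be arbitrary and let $K^p$ be a tame level with $(\pi_f^p)^{K^p}\neq0$.
\begin{enumerate}
\item There is a locally analytic eigenform $f\in\til H^0(K^p)[\psi]$ such that $\pi_f^p$ is the unique irreducible quotient of the $G(\A_f^p)$-representation generated by $f$. If $m(\pi)=0$ and all places above $p$ split, then $f$ is not classical.
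\item If $\Pi_\psi$ is an $L$-packet of generic type, then $\pi_\infty\otimes\pi_p\otimes(\pi_f^p)^{K^p}$ is a subquotient of $\til H^0(K^p)[\psi]^{\la}$. It is a subrepresentation if and only if $m(\pi)>0$.
\end{enumerate}
\end{thmn}

In the introduction of \cite{ludwig}, Ludwig asks whether the members of multiplicity zero of an endoscopic cohomological $L$- or $A$-packet of a classical group occur $p$-adically, and whether some non-classical eigenform accounts for them. Our theorem answers this in completed cohomology for the unitary groups above, and for both kinds of packets. The first evidence was Ludwig's construction of non-classical forms for $\SL_2$ and for a definite inner form \cite{ludwig,ludwig2}. Johansson and Ludwig \cite{JL} then computed the overconvergent eigenspaces for $\SL_2$ over totally real fields and found the non-automorphic members in them. These results concern tempered packets. They are proved on eigenvarieties, so they are confined to finite slope. Non-classical eigenforms of finite slope are also known for $\mathrm U(3)$ \cite{HHS}, but they are caused by a local phenomenon at $p$ and not by endoscopy.

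We use no eigenvariety. The forms come from the following $p$-adic Jacquet--Langlands correspondence. For even $a$, let $X_a$ be the Shimura variety of the unitary group which has signature $(n-a,a)$ at one real place and agrees with $G$ at all other places. It is compact of dimension $d=a(n-a)$.

\begin{thmn}[Theorem \ref{transfer}] For some $s\geq1$ there are continuous surjections
\[\til H^0(K^p)^{\oplus s}\twoheadrightarrow\til H^d(X_a)\twoheadrightarrow\til H^0(K^p)\]
which commute with $G(\Q_p)$ and with $\cH$.
\end{thmn}

It matters that nothing is localized here, since the Galois representations of endoscopic packets are reducible. It also matters that we compare the spaces and not only their Hecke algebras. Completed homology is in general not finite over the Hecke algebra, so a point of that algebra does not obviously have an eigenvector. Geometric comparisons between different signatures go back to Serre, Ribet, Helm and Tian--Xiao. We rely on the general construction of Xiao and Zhu \cite{XZ}; see \cite{vHS} for a recent approach through Igusa stacks.

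\textbf{Strategy}: A member $\pi$ with the wrong sign becomes automorphic if we change the signature at one real place, so $\pi_f$ occurs in the cohomology of some $X_a$. To bring it back to $G$ we reduce $X_a$ modulo an inert prime $q\neq p$. The supersingular locus consists of middle-dimensional cycles indexed by the Shimura set of $G$. At every finite level the span of these cycles and their Galois conjugates misses $\pi_f$. However, we show that it fills out all but a vanishing proportion of $H^d$ as the level at $p$ grows. The reason is that almost all forms in the tower have large Galois image.

\textbf{Key observation}: This asymptotic statement says that the cokernel of the cycle map on completed cohomology is dual to a torsion module over the Iwasawa algebra. But the middle completed homology has no torsion. So in the limit the cycles span everything, including $\pi_f$, and the Artin--Rees lemma turns this surjectivity into a statement about eigenforms.

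A non-tempered $\pi_f$ may contribute only outside the middle degree. We deal with this by showing that the other degrees are so small that Poincar\'e duality forces each of their eigensystems into the middle degree.

\textbf{Outline of the paper.} Section \ref{sec:background} fixes notation and states the form of the endoscopic classification that we take as input. Section \ref{sec:iwasawa} contains two lemmas on Iwasawa modules. Galois images are studied in Section \ref{sec:galois} and the lower degrees of completed cohomology in Section \ref{sec:below}. The two theorems above are proved in Sections \ref{sec:cycles} and \ref{sec:main}.

\section{Background}\label{sec:background}

Fix a real place $\tau$ of $F^+$. For every even $a$ with $0\leq a\leq n$ there is a hermitian space $V_a$ of signature $(n-a,a)$ at $\tau$ which is isomorphic to $V$ at all other places. Put $G_a=\Res_{F^+/\Q}\mathrm U(V_a)$ and identify $G_a(\A_f)$ with $G(\A_f)$ by an isometry. For a neat level $K$ and a maximal compact subgroup $K_\infty\subset G_a(\R)$ let
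\[X_a(K)=G_a(\Q)\backslash G_a(\A)/K_\infty K,\qquad Y(K)=X_0(K).\]
As $F^+\neq\Q$, the group $G_a$ is anisotropic. So $X_a(K)$ is a smooth projective variety of even dimension $d=a(n-a)$.

For $0<a<n$ it is a Shimura variety with a canonical model over $F$, embedded in $\C$ above $\tau$. Let $Z$ be the torus $\{z\in\Res_{F/\Q}\mathbb G_m: z\bar z\in\mathbb G_m\}$. Then $Z\times G_a$ has connected centre and carries a Shimura datum of PEL type \cite[\S3]{RSZ}. Fix a neat level for $Z$ which is maximal outside $p$. Over a number field independent of $K$, the resulting Shimura variety $X_a^\sharp(K)$ is a disjoint union of copies of $X_a(K)$, indexed by the Shimura set of $Z$. Results for varieties of Hodge type will be applied to $X_a^\sharp(K)$.

\begin{lem}\label{euler} The Euler characteristic of $X_a(K)$ is $\binom na\,\#Y(K)$.
\end{lem}
\begin{proof} The compact dual of the symmetric space is a Grassmannian, of Euler characteristic $\binom na$. By Hirzebruch proportionality, the Euler characteristic of $X_a(K)$ is $(-1)^d\binom na$ times $\operatorname{vol}(G_a(\Q)\backslash G_a(\A))/\operatorname{vol}(G(\R)K)$, for compatible measures on the two inner forms. This ratio is $\#Y(K)$, because $G$ and $G_a$ both have Tamagawa number $2$.
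\end{proof}

A discrete parameter is a formal sum $\psi=\psi_1\boxplus\dots\boxplus\psi_r$ of distinct conjugate self-dual terms $\psi_i=\phi_i[k_i]$ of sign $(-1)^{n-1}$ and total dimension $n$. Here $\phi_i$ is a cuspidal representation of a general linear group over $F$ and $[k_i]$ is the $k_i$-dimensional representation of Arthur's $\SL_2$. We call $\psi$ \emph{generic} if all $k_i=1$. We call it \emph{cohomological} if it has the infinitesimal character of an irreducible algebraic representation $W$ of $G$. Put $A_\psi=\bigoplus_i(\Z/2)e_i$ and let $\varepsilon_\psi$ be Arthur's character of this group.

The local packet of $\psi$ at a place $v$ is a finite multiset of representations, each labelled by a character of $A_\psi$. It depends on $V_a$ only through $V_{a,v}$. The global packet $\Pi_\psi(V_a)$ is the restricted product of the local ones, and $\eta_\pi$ denotes the product of the local labels of $\pi$. We write $\Pi_\psi=\Pi_\psi(V)$.

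\begin{thm}[Endoscopic classification]\label{amf}\leavevmode
\begin{enumerate}
\item The automorphic spectrum of $G_a$ is the sum, over all $\psi$, of those $\pi\in\Pi_\psi(V_a)$ with $\eta_\pi=\varepsilon_\psi$. For every $\pi\in\Pi_\psi(V_a)$, both characters are trivial on $e_1+\dots+e_r$.
\item The local packet at a split place is a singleton. A member which is spherical for a hyperspecial subgroup has the Satake parameter given by $\psi_v$. For generic $\psi$ the local packets are $L$-packets, and have no repetitions.
\item Let $\psi$ be cohomological and write $\psi_\tau=\bigoplus_j\chi_j[n_j]$ with characters $\chi_j$ of $\C^*$. The packet at $\tau$ consists of the representations $A_{\mathfrak q}(\lambda)$ attached to the Levi subgroups $\prod_j\mathrm U(n_j-a_j,a_j)$, where $\sum_j a_j=a$. The label of such a member sends $e_i$ to $c_i\prod_j(-1)^{a_j}$, where $j$ runs over the summands coming from $\psi_i$ and the sign $c_i$ depends neither on $(a_j)$ nor on $a$.
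\end{enumerate}
\end{thm}

See \cite{mok,KMSW}, together with \cite{CZ} for non-generic parameters of anisotropic groups and \cite{MR} for (3). These works depend on the stabilization of the twisted trace formula, whose status is discussed in \cite{AGIKMS}. Our results inherit this dependence. The representations in (3) have non-zero $(\fg,K_\infty)$-cohomology with coefficients in $W^\vee$. For generic $\psi$ they are discrete series.

Fix a tame level $K^p$ and a finite set $S$ of primes, containing $p$, outside which $F$ is unramified and $K^p$ is a product of hyperspecial subgroups. Then $\cH=\cH_S\otimes\T$, where $\T$ is the unramified Hecke algebra over $E$. By the Satake isomorphism $\T\otimes\Qbar_p$ is a domain.

An automorphic representation $\pi$ of $G$ of tame level $K^p$ has a semisimple Galois representation $\rho_\pi:\Gal(\Qbar/F)\to\GL_n(\Qbar_p)$, see \cite{CH}. It is unramified outside $S$, it matches the Satake parameters of $\pi$, and its Hodge--Tate weights are regular. It is reducible unless the parameter of $\pi$ has $r=k_1=1$. If $\pi$ is supercuspidal at a split place above $p$, then $\rho_\pi$ is irreducible, by local-global compatibility \cite{caraiani}.

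Fix a lattice in $V$. For $\nu\geq0$ let $K_{p,\nu}\subset G(\Q_p)$ be the principal congruence subgroup of level $p^{\nu_0+\nu}$. We take $\nu_0$ so large that $K_{p,0}$ is uniform, $K_{p,\nu}=K_{p,0}^{p^\nu}$ and $K_\nu:=K^pK_{p,\nu}$ is neat. We are free to increase $\nu_0$. Let $\cO$ be the ring of integers of $E$ and put
\[i_\nu=[K_0:K_\nu],\qquad \Lambda=\cO[[K_{p,0}]][1/p].\]
The ring $\Lambda$ is a noetherian domain of finite global dimension. We refer to \cite{emerton,CE} for the following facts. The completed homology
\[\til H_i(X_a)=\big(\varprojlim_\nu H_i(X_a(K_\nu),\cO)\big)[1/p]\]
is a finitely generated $\Lambda$-module. Its continuous dual is the completed cohomology $\til H^i(X_a)$, an admissible Banach representation of $G(\Q_p)$, and this duality is exact. We let $\cH$ act on homology by transposition. We have $\til H^0(Y)=\til H^0(K^p)$, and $\til H_0(Y)$ is free of rank $\#Y(K_0)$. There are spectral sequences
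\begin{align}
H^i(K_{p,\nu},\til H^j(X_a)\otimes W^\vee)&\Longrightarrow H^{i+j}(X_a(K_\nu),\cW^\vee),\label{HS}\\
\Ext^i_\Lambda(\til H_j(X_a),\Lambda)&\Longrightarrow\til H_{2d-i-j}(X_a),\label{PD}
\end{align}
where $\cW^\vee$ is the local system attached to $W^\vee$. The first is $\cH$-equivariant, and for $\nu=0$ its terms are $\Ext^i_\Lambda(\til H_j(X_a),W^\vee)$. The second comes from Poincar\'e duality. It exchanges $h\in\cH$ with $h^\vee$, where $h^\vee(g)=h(g^{-1})$. Finally, $\til H_j(X_a)=0$ for $j>d$ by \cite{RC}.

\section{Modules over the Iwasawa algebra}\label{sec:iwasawa}

\begin{lem}\label{harris} Let $M$ be a finitely generated $\Lambda$-module. As $\nu\to\infty$,
\[\dim M_{K_{p,\nu}}=i_\nu\rk M+o(i_\nu),\qquad \dim H_i(K_{p,\nu},M)=o(i_\nu)\quad(i>0).\]
\end{lem}
\begin{proof} The first formula is due to Harris \cite{harris}. Applying it to the terms of an exact sequence $0\to M'\to\Lambda^k\to M\to0$ gives the second for $i=1$. The general case follows by dimension shifting.
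\end{proof}

Let $A$ be a noetherian $E$-algebra and let $x=(x_1,\dots,x_k)$ be central variables. We consider $A[x]$-modules which are finitely generated over $A$, and write $xM=\sum_i x_iM$.

\begin{defn} Such a module $M$ is called \emph{$x$-divisible} if $xM=M$.
\end{defn}

In our applications $x$ is a commuting family in $\cH$. Then $\til H_i(X_a)$ is $x$-divisible if and only if $x$ has no common kernel on $\til H^i(X_a)$. Likewise, a finite-dimensional module is $x$-divisible if and only if $x$ has no common kernel on it.

\begin{lem}\label{divisible}\leavevmode
\begin{enumerate}
\item If $N\subset M$, then $N\cap(x)^cM\subset xN$ for some $c$. In particular, $x$-divisibility passes to subquotients and extensions.
\item If $A=\Lambda$ and $M$ is $x$-divisible, then so is $\Ext^i_\Lambda(M,P)$ for all $i$, whenever $P=\Lambda$ or $P$ is finite-dimensional.
\end{enumerate}
\end{lem}
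\begin{proof} (1) The Rees algebra of the ideal $(x)\subset A[x]$ is a quotient of a polynomial ring over $A$ in central variables. It is therefore noetherian, and the usual proof of the Artin--Rees lemma applies.

(2) The Koszul homology groups of $x$ on an $x$-divisible module $M$ are subquotients of sums of copies of $M$, and they are killed by $x$. By (1) they vanish. Hence the Koszul complex of $x$ on $R\Hom_\Lambda(M,P)$ is acyclic as well. The groups $H^i=\Ext^i_\Lambda(M,P)$ are finitely generated over $\Lambda^{\mathrm{op}}$ or over $E$, and almost all are zero. Suppose $i$ is maximal such that $H^i$ is not $x$-divisible. The higher groups have no Koszul homology, so $H^i/xH^i\neq0$ survives in the spectral sequence of that Koszul complex. This is a contradiction.
\end{proof}

\section{Galois images in a $p$-adic tower}\label{sec:galois}

Let $\cA$ be the set of automorphic representations of $G$ of tame level $K^p$ with $\pi_\infty$ trivial. Thus $\sum_{\pi\in\cA}m(\pi)\dim\pi_f^{K_\nu}=i_\nu\,\#Y(K_0)$.

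\begin{defn} A subset $\mathcal B\subset\cA$ is \emph{negligible} if $\sum_{\pi\in\mathcal B}m(\pi)\dim\pi_f^{K_\nu}=o(i_\nu)$.
\end{defn}

The next lemma is a standard form of Plancherel equidistribution.

\begin{lem}\label{plancherel} For $0\neq t\in\T\otimes\Qbar_p$, the set of $\pi\in\cA$ with $t(\pi)=0$ is negligible.
\end{lem}
\begin{proof} We work over $\C$. The trace of an unramified Hecke operator $h$ on $H^0(Y(K_\nu),\C)$ is
\[\sum_{y\in Y(K_\nu)}\ \sum_{\gamma\in G(\Q)}(h\otimes1_{K_{p,\nu}})(y^{-1}\gamma y).\]
The representatives $y$ can be chosen in a compact set independent of $\nu$, so only a fixed finite set of $\gamma$ can contribute. For large $\nu$ only $\gamma=1$ does, and the trace is $h(1)\#Y(K_\nu)$.

Apply this to the powers of $t^*t$. The normalized spectral measures of $t^*t$ have uniformly bounded support. So they converge weakly to the image of the spherical Plancherel measure under $|\hat t|^2$, where $\hat t$ is the Satake transform. By Macdonald's formula the Plancherel measure is absolutely continuous on a compact torus, on which $\hat t$ is a non-zero Laurent polynomial. Hence the limit gives mass zero to the closed set $\{0\}$, and the lemma follows.
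\end{proof}

The use of supercuspidal types in the next proof is inspired by \cite{EP}.

\begin{lem}\label{irreducible} The set of $\pi\in\cA$ with $\rho_\pi$ reducible is negligible.
\end{lem}
\begin{proof} For $g\in\Gal(\Qbar/F)$ let $t_g$ be the operator on locally constant forms which acts on each $\pi\in\cA$ by $\tr\rho_\pi(g)$. By Chebotarev's theorem, at each level $t_g$ is a limit of integral Hecke operators at split places. So it preserves $\cO$-valued functions and extends to a continuous endomorphism of $\til H^0(Y)$ commuting with $G(\Q_p)$.

Let $R\subset\til H^0(Y)$ be the common kernel of the operators $\det(t_{g_ig_j})_{i,j}$, for all tuples $(g_1,\dots,g_{n^2})$. These determinants all vanish on $\pi$ if and only if the image of $\rho_\pi$ does not span the matrix algebra. Hence $R^{K_{p,\nu}}\otimes\Qbar_p$ is the contribution of the $\pi$ with $\rho_\pi$ reducible. By Lemma \ref{harris} we have to show that the dual module $R^\vee$ has rank zero.

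Suppose not. Then there is a non-zero map $R^\vee\to\Lambda$, and its cokernel has rank zero. By Lemma \ref{harris}, the image of $(R^\vee)_{K_{p,\nu}}$ in $E[K_0/K_\nu]$ has codimension $o(i_\nu)$.

Let $v\mid p$ be a split place, with valuation ring $\cO_v$, uniformizer $\varpi$ and residue field $k$. Choose a non-trivial additive character $\theta$ of $k$ and a matrix $\xi\in M_n(k)$ with irreducible characteristic polynomial. For $\nu\geq1$ define a character of $U_\nu=1+\varpi^{-1}p^{\nu_0+\nu}M_n(\cO_v)$ by
\[\chi(1+\varpi^{-1}p^{\nu_0+\nu}y)=\theta(\tr(\xi\bar y)).\]
The $\chi^{-1}$-eigenspace in $\Qbar_p[K_0/K_\nu]$ has dimension $i_\nu/(\#k)^{n^2}$. So for large $\nu$ the character $\chi$ occurs in $R^{K_{p,\nu}}\otimes\Qbar_p$. That is, it occurs in $\pi_v$ for some $\pi$ with $\rho_\pi$ reducible.

Then $\pi_v$ is not supercuspidal, so it embeds in a representation induced from a proper parabolic subgroup, with unipotent radical $N$ say. A non-zero $\chi$-eigenfunction in the induced representation is non-zero at some $g\in\GL_n(\cO_v)$. This forces $\chi$ to be trivial on $U_\nu\cap g^{-1}Ng$. Thus $\xi$ is orthogonal to the nilradical of a proper parabolic subalgebra of $M_n(k)$, and so lies in that subalgebra. This contradicts the choice of $\xi$.
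\end{proof}

We say that $\pi$ has \emph{large image} if the Zariski closure of the image of $\rho_\pi$ contains $\SL_n$.

\begin{prop}\label{large} Outside a negligible set, all $\pi\in\cA$ have large image.
\end{prop}
\begin{proof} By Lemma \ref{irreducible} we may assume that $\rho_\pi$ is irreducible. Let $H$ be the Zariski closure of its image. The identity component $H^0$ is reductive and contains a regular Hodge--Tate cocharacter. So $\Qbar_p^n$ is a sum of pairwise non-isomorphic irreducible representations of $H^0$, which $H$ permutes transitively.

Suppose that there is more than one summand. We get a non-trivial homomorphism $\Gal(\Qbar/F)\to S_n$ unramified outside $S$. There are finitely many of these, by Hermite's theorem. Choose a finite set of split places outside $S$ such that each of them is non-trivial on the Frobenius at one of these places. A matrix which permutes the summands non-trivially has two eigenvalues with the same $n!$-th power. So a fixed non-zero element of $\T\otimes\Qbar_p$ vanishes on all such $\pi$.

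Now suppose that $H^0$ is irreducible and that its derived group $H'$ is not $\SL_n$. Up to conjugacy there are finitely many possibilities for $H'$. A connected reductive subgroup of $\GL_n$ of rank $n$ is a Levi subgroup, so $\mathbb G_mH'$ has rank less than $n$. Moreover $\mathbb G_mH'$ has finite index in the normalizer of $H'$, which contains $H$. Hence the characteristic polynomials of elements of $H$ lie in a proper closed subvariety independent of $\pi$. Looking at one split place, we again find a fixed non-zero Hecke operator which vanishes on $\pi$.

In both cases we conclude by Lemma \ref{plancherel}.
\end{proof}

\section{Completed cohomology below the middle degree}\label{sec:below}

In this section $0<a<n$, and we drop $X_a$ from the notation for completed (co)homology. Let $\fg=\operatorname{Lie}G\otimes\C_p$. Let $\Fl$ be the flag variety of the Shimura datum, a Grassmannian of dimension $d$, viewed as a scheme over $\C_p$. Its anticanonical bundle $\cL$ is very ample. For $y\in\Fl$ let $\mathfrak p_y\subset\fg$ be the stabilizer, and let $\mathfrak n^0\subset\cO_\Fl\otimes\fg$ be the subbundle of nilradicals.

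Let $\cX$ be the inverse limit of the topological spaces underlying the adic spaces $X_a(K_\nu)_{\C_p}$. It carries the sheaf $\cO^\la$ of locally analytic sections of the completed structure sheaf, on which $\fg$ acts by derivations. The Hodge--Tate period map gives a $\fg$-equivariant morphism of ringed spaces $\pi_\HT:(\cX,\cO^\la)\to\Fl$.

\begin{thm}[\cite{RC}, \cite{LP}]\label{sen}\leavevmode
\begin{enumerate}
\item There are $\fg$-equivariant isomorphisms $H^i(\cX,\cO^\la)\cong(\til H^i\widehat\otimes_E\C_p)^\la$.
\item The sheaf $\cO^\la$ is killed by $\mathfrak n^0$.
\item $H^i(\cX,\pi_\HT^*\cL^{-k})=0$ for $i<d$ and $k\geq1$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are Rodr\'iguez Camargo's generalization of Pan's geometric Sen theory. The bundle $\pi_\HT^*\cL$ is the pullback of the ample canonical bundle of $X_a(K_0)$, and (3) is the locally analytic form, due to Lan and Pan, of a Kodaira vanishing theorem of Bhatt.

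Lan and Pan use (3) to restrict the infinitesimal characters below the middle degree. See also \cite{pan} for Hilbert modular varieties. What we need is a bound on codimensions, of the kind familiar from generic vanishing theory.

\begin{prop}\label{codim} For $1\leq j\leq d$ and $i\leq2j$ we have $\Ext^i_\Lambda(\til H_{d-j},\Lambda)=0$.
\end{prop}
\begin{proof} Let $\fa\subset U(\fg)$ be the annihilator of $H^{d-j}(\cX,\cO^\la)$. Identify $\fg$ with its dual by the trace form and put $\Fl^\xi=\{y:\xi\in\mathfrak p_y\}$ for $\xi\in\fg$. We first show that the associated variety of $U(\fg)/\fa$ is contained in
\[\Sigma_j=\{\xi\in\fg:\dim\Fl^\xi\geq j\}.\]

Let $\cD$ be the enveloping algebra of the Lie algebroid $(\cO_\Fl\otimes\fg)/\mathfrak n^0$. By the Poincar\'e--Birkhoff--Witt theorem it is flat over $\cO_\Fl$, and $\operatorname{gr}\cD$ is the sheaf of functions on the vector bundle $\til\fg=\{(y,\xi):\xi\in\mathfrak p_y\}$. By Theorem \ref{sen}(2), $\cO^\la$ is a left module over $\pi_\HT^{-1}\cD$.

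Choose $j$ sections of $\cL$ whose zero scheme $Q$ has codimension $j$. Let $\cK$ be their Koszul complex, so that $\cK^0=\cO_\Fl$ and $\cK^{-k}$ is a sum of copies of $\cL^{-k}$ for $1\leq k\leq j$. The groups $H^{d-j-1+k}(\cX,\pi_\HT^*\cK^{-k})$ vanish for these $k$, by Theorem \ref{sen}(3). Therefore
\begin{equation}\label{lefschetz}
H^{d-j}(\cX,\cO^\la)\longrightarrow H^{d-j}(\cX,\pi_\HT^*\cK)
\end{equation}
is injective.

Consider the right $U(\fg)$-module $B=H^0(\Fl,\cO_Q\otimes\cD)$, and let $u$ lie in the kernel of $U(\fg)\to B$. The complex $\cK\otimes\cD$ is a locally free resolution of the right $\cD$-module $\cO_Q\otimes\cD$. So the composite
\[\cD\xrightarrow{\ u\cdot\ }\cD\longrightarrow\cK\otimes\cD\]
is zero in the derived category of right $\cD$-modules. Pull back to $\cX$ and take the derived tensor product with $\cO^\la$ over $\pi_\HT^{-1}\cD$. We find that the action of $u$ followed by (\ref{lefschetz}) is zero, so $u\in\fa$.

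Thus $U(\fg)/\fa$ is a subquotient of $B$. Now $\operatorname{gr}B$ embeds in the ring of functions on $\til\fg|_Q$. By properness this ring is a finite module over $\operatorname{Sym}\fg$, supported on the set of $\xi$ with $\Fl^\xi\cap Q\neq\emptyset$. If $\dim\Fl^\xi<j$, then a general $Q$ misses $\Fl^\xi$. This proves the claim about the associated variety.

The variety $\Fl^\xi$ is the image of the variety of Borel subalgebras containing $\xi$. The Grothendieck--Springer map is small \cite{lusztig}, so $\Sigma_j$ has codimension at least $2j+1$. Let $U$ be the enveloping algebra over $E$ and let $\fa'\subset U$ be the annihilator of the dual of $(\til H^{d-j})^\la$. By Theorem \ref{sen}(1), $\fa'\otimes_E\C_p$ contains the antipode of $\fa$. So the associated variety of $U/\fa'$ also has codimension at least $2j+1$. Passing to graded modules gives $\Ext^i_U(U/\fa',U)=0$ for $i\leq2j$.

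Finally write the distribution algebra of $K_{p,0}$ as $D=\varprojlim D_\varrho$. For a cofinal set of radii $\varrho$, the Banach algebra $D_\varrho$ is Auslander regular and flat over $\Lambda$ \cite[\S\S4, 8]{ST}, and flat over $U$ \cite[\S2]{SS}. The dual of $(\til H^{d-j})^\la$ is $D\otimes_\Lambda\til H_{d-j}$ \cite[Theorem 7.1]{ST}. Hence $D_\varrho\otimes_\Lambda\til H_{d-j}$ is a quotient of a finite sum of copies of $D_\varrho\otimes_UU/\fa'$. Over an Auslander regular ring the grade of a quotient is at least that of the module. So $\Ext^i_\Lambda(\til H_{d-j},\Lambda)\otimes_\Lambda D_\varrho=0$ for $i\leq2j$ and all these $\varrho$. As $D$ is faithfully flat over $\Lambda$ \cite[Theorem 5.2]{ST}, the proposition follows.
\end{proof}

\begin{prop}\label{middle}\leavevmode
\begin{enumerate}
\item The $\Lambda$-module $\til H_d$ is torsion-free of rank $\binom na\#Y(K_0)$.
\item Let $x$ be a finite commuting family in $\cH$. If $\til H_d$ is $x$-divisible, then so are all $\til H_i$ and all $H^i(X_a(K_0),\cW^\vee)$.
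\end{enumerate}
\end{prop}
\begin{proof} The terms of (\ref{PD}) which contribute to $\til H_{d-k}$ are the groups
\[\Ext^{k+j}_\Lambda(\til H_{d-j},\Lambda),\qquad j\geq0.\]
By Proposition \ref{codim} they vanish unless $j=0$ or $j<k$.

For $k=0$ we get an embedding $\til H_d\hookrightarrow\Hom_\Lambda(\til H_d,\Lambda)$, so $\til H_d$ is torsion-free. The other $\til H_i$ have rank zero, again by Proposition \ref{codim}. A triangulation of $X_a(K_0)$ gives a finite free complex computing completed homology, so the rank of $\til H_d$ is given by Lemma \ref{euler}.

Suppose that $\til H_d$ is $x$-divisible. By the embedding above and Lemma \ref{divisible}, it is also $x^\vee$-divisible. For $k\geq1$ only terms with $j<k$ contribute. So Lemma \ref{divisible} shows, by induction on $k$, that $\til H_{d-k}$ is both $x$-divisible and $x^\vee$-divisible. The last assertion follows from the same lemma and (\ref{HS}).
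\end{proof}

For the second part of the main theorem we need to know that generic eigensystems do not occur below the middle degree at all. The argument is Koshikawa's \cite{koshikawa}, made uniform in the level as in \cite[\S2]{AHTW}.

Let $\ell\notin S$ be a prime that splits completely in $F$, and fix an embedding $\Qbar\to\Qbar_\ell$. Over $\Q_\ell$ the group $Z\times G_a$ is a product of a split torus and copies of $\GL_n$. The Hodge cocharacter is non-central in exactly one of these copies. Let $\Delta\in\T$ be the Hecke operator of that copy with Satake transform $\prod_{i\neq j}(1-\ell z_i/z_j)$. Note that $\Delta^\vee=\Delta$.

\begin{lem}\label{generic} A power of $\Delta$ kills $\til H^i$ for all $i<d$.
\end{lem}
\begin{proof} We may assume $\sqrt\ell\in\cO$. Replace the hyperspecial level $K_\ell$ of $X_a^\sharp$ by its first congruence subgroup, which is pro-$\ell$. Let $\Delta'$ be a non-zero integral multiple of $\Delta$, viewed in the Hecke algebra of the new level. By Poincar\'e duality it suffices to find $c$, independent of $\nu$ and $s$, such that $(p\Delta')^c$ kills the cohomology with coefficients in $\cO/p^s$ in degrees greater than $d$.

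By Mantovan's formula \cite[Theorem 8.26]{DHKZ}, the cohomology complex has a finite Hecke-equivariant filtration indexed by the Newton strata $b$. The graded pieces are
\[R\Gamma(\mathrm{Ig}^b,\cO/p^s)\otimes^{L}_{J_b(\Q_\ell)}C_b.\]
Here $\mathrm{Ig}^b$ is the Igusa variety. Up to shift and twist, $C_b$ is the compactly supported $\cO$-cohomology of the local Shimura variety, and it is independent of $\nu$ and $s$. For ordinary $b$ the graded piece lies in degrees at most $d$, because $\mathrm{Ig}^b$ is affine (see \cite{koshikawa}).

Let $b$ be non-ordinary. Then $J_b$ has a factor $\GL_k(D')$ with $D'$ a non-commutative division algebra. Let $z$ be the function on semisimple $L$-parameters which equals the Satake transform of $\Delta$ on unramified parameters and vanishes on all others. By \cite[Chapter IX]{FS}, $z$ defines an element of the Bernstein centre of each of the two groups acting on the local Shimura variety, and the two elements act in the same way on its rational cohomology. On $K_\ell$-fixed vectors the first acts by $\Delta$.

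The second element is zero. Indeed, by \cite{HKW} the Fargues--Scholze parameter of an irreducible representation of $\GL_k(D')$ is the usual semisimplified parameter. If it is unramified, then two of its Frobenius eigenvalues have ratio $\ell$. So $z$ vanishes on all irreducible representations of $J_b(\Q_\ell)$, and the Bernstein centre is reduced.

Hence $\Delta'$ kills the cohomology of the bounded complex $C_b[1/p]$, and so it is a nilpotent endomorphism of this complex. Now $C_b$ is a compact object in the derived category of smooth $\cO[J_b(\Q_\ell)]$-modules \cite[Theorem IX.3.1]{FS}. Therefore a power of $p\Delta'$ is zero on $C_b$, and hence on the graded piece. There are finitely many $b$, so we are done.
\end{proof}

\section{Supersingular cycles}\label{sec:cycles}

Now let $a$ be even with $0<a\leq n$, and write $X=X_a$. If $a=n$, then $d=0$ and Proposition \ref{middle} remains true, because $\til H_0(X)$ is free and there are no other degrees. This case is not empty: $G_n$ is isomorphic to $G$, but not compatibly with our identification of the finite adelic points.

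Choose an odd prime $q\notin S$ whose Frobenius in the Galois closure of $F$ is complex conjugation. Then $q$ splits completely in $F^+$ and the places above it are inert in $F$. We fix an embedding $\Qbar\to\Qbar_q$ and a trivialization of $\Z_p(1)$.

\begin{prop}\label{cycles} For all sufficiently small $K=K^pK_p$ there are maps
\[\alpha_K:H^0(Y(K),\cO)\longrightarrow H^d(X(K),\cO)\]
with the following properties.
\begin{enumerate}
\item They commute with pullback and pushforward under change of $K_p$, and with translation by $G(\Q_p)$. After inverting $p$ they commute with $\cH$.
\item Outside a negligible set of $\pi\in\cA$, every $\alpha_K$ is injective on the $\pi$-isotypic part of $H^0(Y(K),\Qbar_p)$.
\end{enumerate}
\end{prop}
\begin{proof} Suppose first that $a<n$. We apply \cite[Theorem 1.1.4]{XZ} to $X^\sharp(K)$ at the prime $q$. Its hypothesis is that the representation of the dual group attached to the Shimura datum has a weight whose sum over the Frobenius orbit is central. Up to sign and a central shift, the weights are the characteristic functions of the subsets $J\subset\{1,\dots,n\}$ of size $a$. Frobenius acts by $(\lambda_i)\mapsto(-\lambda_{n+1-i})$. As $a$ is even, some $J$ is stable under $i\mapsto n+1-i$, so the hypothesis holds.

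The theorem, together with the Rapoport--Zink uniformization in \cite[\S1.2]{XZ}, gives the following. There is an inner form $Z\times I$ of $Z\times G_a$, with $I(\R)$ compact, and an isomorphism $I(\A_f)\cong G_a(\A_f)$ in the inner class. The basic locus of the special fibre is pure of dimension $d/2$. Its irreducible components fall into finitely many families, each indexed by the Shimura set of $Z\times I$, compatibly with the action of $(Z\times I)(\A_f^q)$ on the tower. The cycle class map is injective on an isotypic component if the Satake parameter at $q$ is general. This means that it avoids a certain divisor defined by relative roots \cite[\S1.4]{XZ}.

Fix one family and sum its cycles over the Shimura set of $Z$. The integral model is smooth and proper, so we obtain classes in the cohomology of $X^\sharp(K)$. They are invariant under $Z(\A_f^q)$, which acts transitively on the Shimura set of $Z$ by weak approximation. So they are pulled back from $X(K)$. In this way we get a map from functions on $I(\Q)\backslash I(\A_f)/K$ to $H^d(X(K),\cO)$, which commutes with pullback and with translations away from $q$. It commutes with pushforward too, since the covering groups act freely on the set of components. If $a=n$, we take $I=G_n$ and the identity map instead.

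Next we compare $I$ with $G$. By the Hasse principle for adjoint groups they are isomorphic as inner forms. The composite $G(\A_f)\cong I(\A_f)\cong G_a(\A_f)=G(\A_f)$ is then conjugation by an element $g\in G_\ad(\A_f)$, which we lift to a unitary similitude. It comes from $G(\A_f)$ exactly when its multiplier is a norm. This is automatic for odd $n$. For even $n$ every totally positive element of $F^+$ is the multiplier of a rational similitude. Since there is an inert place above $q$, class field theory shows that these elements and the norms generate the finite id\`eles of $F^+$ away from $q$.

So after changing the isomorphism $G\cong I$ and translating, we may assume that $g$ is trivial away from $q$. The cycles are then indexed by $Y(K^qK_q')$ for a hyperspecial subgroup $K_q'\subset G(\Q_q)$. We define $\alpha_K$ as the composite of the cycle map with
\[H^0(Y(K),\cO)\to H^0(Y(K^qK_q'),\cO),\qquad f\mapsto\sum_{k\in K_q'/K_q'\cap K_q}kf.\]

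In (1) it only remains to treat the Hecke operators at $q$. Over $\Qbar_p$, both sides are sums of spaces $\pi_f^K$ with $\pi$ automorphic. The eigenvalues away from $q$ determine the parameter of $\pi$, and by Theorem \ref{amf}(2) the parameter determines the eigenvalues at $q$. So equivariance at $q$ is automatic.

For (2), the convolution $1_{K_q}*1_{K_q'}*1_{K_q}$ is a non-zero element of $\T$. The displayed map is injective on the $\pi$-isotypic part whenever this element does not vanish on $\pi$. The Satake parameter at $q$ is general whenever another fixed non-zero element of $\T\otimes\Qbar_p$ does not vanish on $\pi$. Now apply Lemma \ref{plancherel}.
\end{proof}

For $a<n$, let $L\subset\C$ be a finite Galois extension of $\Q$ containing $F$, over which $X^\sharp$ is a disjoint union of copies of $X$. The group $\Gamma=\Gal(\Qbar/L)$ acts on the cohomology of the tower $X(K)$ and commutes with all Hecke operators. For $a=n$ we let $\Gamma$ be trivial. The next lemma is a simple case of an argument of Nekov\'a\v r \cite{nekovar}.

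\begin{lem}\label{orbit} Let $\pi\in\cA$ have large image. Let $R\neq0$ be a $\Gamma$-stable subspace of $H^d(X(K_\nu),\Qbar_p)$ on which $\T$ acts by the eigenvalues of $\pi$. Then $\dim R\geq\binom na$.
\end{lem}
\begin{proof} We may assume that $a<n$ and that $R$ is irreducible. We use the congruence relation \cite{wedhorn,DHKZ} at the good primes of $L$ of degree one. It says that Frobenius on $R$ is killed by its characteristic polynomial on $(\wedge^a\rho)\otimes\omega$. Here $\omega$ is a fixed power of the cyclotomic character, and $\rho$ is $\rho_\pi$ or its dual, according to the sign convention. By Chebotarev's theorem the same relation holds for all elements of $\Gamma$. It therefore holds on the Zariski closure $H$ of $\Gamma$ in $\GL(R)\times\GL_n\times\mathbb G_m$, which is reductive.

Restrict the relation to a maximal torus of $H^0$. We find that every weight of $R$ is a weight of $(\wedge^a\rho)\otimes\omega$. The image of $H^0$ in $\GL_n$ contains $\SL_n$. So these $\binom na$ weights are distinct and form a single orbit under the Weyl group of $H^0$. Hence all of them occur in $R$.
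\end{proof}

\begin{thm}\label{transfer} For some $s\geq1$ there are continuous surjections
\[\til H^0(Y)^{\oplus s}\twoheadrightarrow\til H^d(X)\twoheadrightarrow\til H^0(Y)\]
which commute with $G(\Q_p)$ and with $\cH$.
\end{thm}
\begin{proof} Put $M=\til H_0(Y)$ and $N=\til H_d(X)$. We construct equivariant injections $N\hookrightarrow M^s$ and $M\hookrightarrow N$.

The maps $\alpha_K$ are integral and commute with pullback, so they induce a continuous map $\alpha:\til H^0(Y)\to\til H^d(X)$. It commutes with $G(\Q_p)$ and $\cH$, because it does so on the dense subspace of locally constant functions. For $\sigma\in\Gamma$ consider the dual map $(\sigma\alpha)^\vee:N\to M$, and let $N'$ be the intersection of all the kernels. Among the finite intersections choose one of minimal rank. As $M$ is torsion-free, it equals $N'$. So $N/N'$ embeds in some $M^s$, and we must show that $N'=0$.

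Let $B_\nu\subset H^d(X(K_\nu),E)$ be the span of the $\Gamma$-conjugates of the image of $\alpha_{K_\nu}$. Call $\pi\in\cA$ \emph{good} if it has large image and lies outside the exceptional set of Proposition \ref{cycles}(2). The remaining $\pi$ form a negligible set, by Proposition \ref{large}. A good $\pi$ has a generic parameter, so $m(\pi)=1$.

Let $\pi$ be good with $\pi_f^{K_\nu}\neq0$. This space is a simple module for the full Hecke algebra of level $K_\nu$, and $\alpha_{K_\nu}$ restricts to a non-zero homomorphism from it to $H^d(X(K_\nu),\Qbar_p)$. Let $R_\pi$ be the span of the $\Gamma$-conjugates of this homomorphism. Evaluation at a non-zero vector embeds $R_\pi$ in the cohomology, so $\dim R_\pi\geq\binom na$ by Lemma \ref{orbit}. Different $\pi$ give non-isomorphic simple modules. Hence $\bigoplus_{\pi\text{ good}}R_\pi\otimes\pi_f^{K_\nu}$ embeds in $B_\nu\otimes\Qbar_p$, and
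\[\dim B_\nu\geq\binom na\#Y(K_0)\,i_\nu-o(i_\nu)=i_\nu\rk N-o(i_\nu).\]

By (\ref{HS}) and Lemma \ref{harris}, the kernel of $H^d(X(K_\nu),E)\to\til H^d(X)$ has dimension $o(i_\nu)$. The image of $B_\nu$ consists of $K_{p,\nu}$-invariant functionals on $N$ which vanish on $N'$. Therefore
\[\dim(N/N')_{K_{p,\nu}}\geq i_\nu\rk N-o(i_\nu).\]
By Lemma \ref{harris}, $N'$ has rank zero. By Proposition \ref{middle}(1), $N'=0$.

For the other direction, use Poincar\'e duality to view $\alpha_K$ as a map from $H_0(Y(K),\cO)$ to $H_d(X(K),\cO)$. The limit under pushforward is a $G(\Q_p)$-equivariant map $\beta:M\to N$. The embedding $N\hookrightarrow M^s$ is a limit of maps at finite level, so $N$ injects into $\prod_\nu H_d(X(K_\nu),E)$. Hence $\beta$ commutes with $\cH$. By Lemma \ref{harris}, the image of $\ker\beta$ in $M_{K_{p,\nu}}$ has dimension $i_\nu\rk(\ker\beta)+o(i_\nu)$. This image lies in the kernel of $\alpha_{K_\nu}$, which has dimension $o(i_\nu)$ by Proposition \ref{cycles}(2). So $\ker\beta$ has rank zero, and it vanishes because $M$ is free.
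\end{proof}

\begin{cor}\label{eigenvectors} Let $x$ be a finite commuting family in $\cH$. Suppose that $x$ has a non-zero common kernel on $\til H^i(X)$ or on $H^i(X(K_0),\cW^\vee)$, for some $i$. Then it has a non-zero common kernel on $\til H^0(Y)$.
\end{cor}
\begin{proof} Otherwise $\til H_0(Y)$ is $x$-divisible. By Theorem \ref{transfer} and Lemma \ref{divisible}(1), so is $\til H_d(X)$. This contradicts Proposition \ref{middle}(2).
\end{proof}

\section{Non-automorphic members as $p$-adic automorphic forms}\label{sec:main}

Let $\psi$ be a cohomological discrete parameter with the infinitesimal character of $W$. Every $\pi\in\Pi_\psi$ has $\pi_\infty=W$.

\begin{lem}\label{sign} For every $\pi\in\Pi_\psi$ there are an even $a$ and a degree $i$ such that $\pi_f$ embeds in $\varinjlim_KH^i(X_a(K),\cW^\vee)\otimes\Qbar_p$. If $\psi$ is generic, we can take $i=d$.
\end{lem}
\begin{proof} Let $J$ be the set of indices $k$ with $\eta_\pi(e_k)\neq\varepsilon_\psi(e_k)$. By Theorem \ref{amf}(1), the number $a=\#J$ is even. For each $k\in J$ choose one summand $\chi_j[n_j]$ of $\psi_\tau$ which comes from $\psi_k$, and set $a_j=1$. Set $a_j=0$ for all other summands.

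Replace $\pi_\tau$ by the member of the packet of $\mathrm U(n-a,a)$ attached to $(a_j)$, and keep all other components. We obtain $\pi'\in\Pi_\psi(V_a)$ with $\pi'_f=\pi_f$. By Theorem \ref{amf}(3) the label changes exactly on the $e_k$ with $k\in J$. So $\eta_{\pi'}=\varepsilon_\psi$ and $\pi'$ is automorphic. The lemma now follows from Matsushima's formula.
\end{proof}

\begin{thm}\label{mainthm} Assume Hypothesis $(\star)$. Let $\pi\in\Pi_\psi$ and let $K^p$ be a tame level with $(\pi_f^p)^{K^p}\neq0$. Then the following holds for sufficiently large $E$.
\begin{enumerate}
\item There is a locally analytic vector $f\in\til H^0(K^p)[\psi]$ such that $\pi_f^p$ is the unique irreducible quotient of the $G(\A_f^p)$-representation generated by $f$. If no automorphic member of $\Pi_\psi$ has tame part $\pi_f^p$, then $f$ is not classical. This is the case if $m(\pi)=0$ and all places above $p$ split.
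\item If $\psi$ is generic, then $\pi_\infty\otimes\pi_p\otimes(\pi_f^p)^{K^p}$ is a subquotient of $\til H^0(K^p)[\psi]^\la$, as a locally analytic representation of $G(\Q_p)$ with an action of $\cH$. It is a subrepresentation if and only if $m(\pi)>0$.
\end{enumerate}
\end{thm}
\begin{proof} Choose $a$ and $i$ as in Lemma \ref{sign}. If $a=0$, then $\pi$ is automorphic and everything follows from (\ref{classical}). So let $a>0$. We increase $\nu_0$ and $E$ so that $\pi_f^{K_0}\neq0$ and $\pi_f$ is defined over $E$. Write $P=(\pi_f^p)^{K^p}$, an absolutely simple $\cH$-module. Put $M=\til H_0(Y)$ and $N=\til H_d(X_a)$.

Let $\mathfrak p\subset\T$ be the maximal ideal attached to $\psi$. As $M$ is noetherian over $\Lambda$, there is a finite family $x'\subset\mathfrak p$ with $x'M=\mathfrak pM$. Its common kernel on $\til H^0(K^p)$ is $\til H^0(K^p)[\psi]$.

(1) The algebra $\cH_S$ is finite over its centre, and the centre is finitely generated \cite{bernstein}. Let $x''$ be a finite set of generators of the maximal ideal of the centre that kills $P$. Then $\overline\cH=\cH_S/(x'')$ is a finite-dimensional algebra and $P$ is a simple module over it. Choose $e\in\cH_S$ whose image $\bar e$ is an idempotent such that $\overline\cH\bar e$ is the projective cover of $P$.

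The family $x=(x',x'',1-e)$ is commuting. It has a non-zero common kernel on $P$, hence on $H^i(X_a(K_0),\cW^\vee)$. By Corollary \ref{eigenvectors} its common kernel on $\til H^0(K^p)$ is non-zero. This kernel is an admissible Banach representation of $G(\Q_p)$, so it contains a locally analytic vector $f\neq0$ \cite[Theorem 7.1]{ST}.

By construction $f\in\til H^0(K^p)[\psi]$, and $\cH f$ is a non-zero quotient of $\overline\cH\bar e$. So $\cH f$ has a unique maximal submodule, with quotient $P$. Let $\Pi(f)$ be the smooth representation of $G(\A_f^p)$ generated by $f$. Then $\Pi(f)^{K^p}=\cH f$, and the $K^p$-invariants of any proper subrepresentation lie in the maximal submodule. Hence the sum of all proper subrepresentations is proper. The quotient by it is irreducible with $K^p$-invariants $P$, so it is $\pi_f^p$.

If $f$ is classical, then $\Pi(f)$ is a sum of tame parts of automorphic members of $\Pi_\psi$, and $\pi_f^p$ is one of them. If all places above $p$ split, then the local packets at $p$ and at infinity are singletons, and this forces $m(\pi)>0$.

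(2) Put $\Theta=W\otimes\pi_p\otimes P$. This is a simple object in the abelian category of admissible locally analytic representations of $G(\Q_p)$ with a commuting action of $\cH$. Consider the edge map of \cite[Corollary 2.2.18]{emerton},
\[\varinjlim_{K_p}H^d(X_a(K^pK_p),\cW^\vee)\longrightarrow\Hom_{\operatorname{Lie}G}(W,\til H^d(X_a)^\la).\]
For $a=n$ it is injective. For $a<n$ its kernel is built from the completed cohomology in degrees less than $d$, so it is killed by a power of $\Delta$, by Lemma \ref{generic}. As $\psi$ is generic, its Satake parameters at $\ell$ satisfy the Jacquet--Shalika bound $\ell^{-1/2}<|z_j|<\ell^{1/2}$. So $\Delta$ acts on $\pi_f$ by a non-zero scalar, and the edge map is injective on $\pi_p\otimes P$. In both cases $\Theta$ embeds in the locally analytic vectors of the dual of $N/x'N$.

By Theorem \ref{transfer} we have $N\subset M^s$. By Lemma \ref{divisible}(1), $N/x'N$ is a subquotient of $(M/(x')^cM)^s$ for some $c$. The powers of $(x')$ give a finite filtration of the latter module, whose graded pieces are quotients of finite sums of copies of $M/x'M$. All these maps commute with $G(\Q_p)$ and $\cH$, because $x'$ is central in $\cH$. Now dualize and take locally analytic vectors. Both operations are exact \cite[Theorem 7.1]{ST}. As $\Theta$ is simple, it is a subquotient of the locally analytic vectors in the dual of $M/x'M$, that is, of $\til H^0(K^p)[\psi]^\la$.

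Finally, a subrepresentation isomorphic to $\Theta$ consists of locally algebraic vectors. By (\ref{classical}) it exists if and only if $m(\pi)>0$.
\end{proof}

\begin{rem}\leavevmode
\begin{enumerate}
\item The second surjection in Theorem \ref{transfer} gives the same existence statements for the indefinite groups $G_a$. For every even $a$ and every $\pi\in\Pi_\psi(V_a)$, an eigenform as in (1) exists in $\til H^d(X_a)$. For generic $\psi$, the representation $W\otimes\pi_p\otimes(\pi_f^p)^{K^p}$ is a subquotient of $\til H^d(X_a)[\psi]^\la$. To see this, apply Lemma \ref{divisible}(1) to $M\subset N$.
\item For $n=2$ only the case $a=2$ arises, and $\alpha$ is the averaging map between two non-conjugate hyperspecial levels at $q$. A classical eigenform at one level lifts to a generalized eigenform at the other. This resembles the way in which generalized eigenforms for $\GL_2$ give eigenforms for $\SL_2$ in \cite{JL}.
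\item The split place above $p$ is used only in Lemma \ref{irreducible}. The condition $F^+\neq\Q$ makes $X_a$ compact. Without it, the proof of Proposition \ref{middle} would need the analogue of Proposition \ref{codim} for Borel--Moore homology.
\end{enumerate}
\end{rem}

We have not treated the symplectic and orthogonal groups in Ludwig's question, nor unitary groups over $F^+=\Q$. We also do not know whether part (2) of Theorem \ref{mainthm} holds for non-generic $\psi$. It would be interesting to compute the multiplicity of $\Theta$ as a subquotient. The heuristics of \cite{JL} suggest that it is governed by the action of $A_\psi$ on the deformation space of the Galois representation attached to $\psi$.

\end{document}
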